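\documentclass[11pt]{amsart}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sn}{\mathbb S}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}

\title[Neumann eigenvalues without the hemisphere assumption]{Neumann eigenvalues of spherical domains without the hemisphere assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\Sn^n$, $n\ge2$, be a Lipschitz domain with $|\Omega|\le|\Sn^n|/2$, and let $B_\Omega$ be a geodesic ball of the same volume. With no assumption on the position or topology of $\Omega$, we prove that $\mu_1(\Omega)\le\mu_1(B_\Omega)$, with equality only for geodesic balls. This answers a question of Langford--Laugesen and of Bucur--Laugesen--Martinet--Nahon. If the radius $R$ of $B_\Omega$ satisfies $\cos R\ge n^{-1/2}$, and in particular if $|\Omega|\le|\Sn^n|/7$, we also prove
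$$
        \sum_{j=1}^n\frac1{\mu_j(\Omega)}\ge\frac n{\mu_1(B_\Omega)},
$$
in a stronger form. In that range this removes the hemisphere assumption from a theorem of You and Zhang.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main results}
Throughout, $n\ge2$, and a domain is a nonempty connected open set with Lipschitz boundary. The Neumann eigenvalues of a domain $\Omega$ are denoted by
$$
        0=\mu_0(\Omega)<\mu_1(\Omega)\le\mu_2(\Omega)\le\cdots,
$$
and $B_\Omega$ is a geodesic ball with $|B_\Omega|=|\Omega|$.

Szeg\H o \cite{Szego} and Weinberger \cite{Weinberger} showed that Euclidean balls maximize $\mu_1$ at fixed volume. Ashbaugh and Benguria proved the same for domains contained in a hemisphere of $\Sn^n$ \cite{AB1995}. They also conjectured the stronger Euclidean inequality \cite{AB1993}
\begin{equation}\label{eq:AB}
        \sum_{j=1}^n\frac1{\mu_j(\Omega)}\ge\frac n{\mu_1(B_\Omega)}.
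\end{equation}
Versions with $n-1$ terms are due to Xia and Wang \cite{XiaWang} and, in a hemisphere, to Benguria, Brandolini and Chiacchio \cite{BBC}. He, Li and Tang proved \eqref{eq:AB} in $\RR^n$ \cite{HLT}. You and Zhang then proved it in hyperbolic space and for domains contained in an open hemisphere \cite{YZ}. For later extensions, see \cite{CYshift,Meng}.

The hemisphere assumption restricts both the volume and the position of $\Omega$. Some restriction on the volume is necessary: domains with $\mu_1(\Omega)>\mu_1(B_\Omega)$ were constructed by Bucur, Laugesen, Martinet and Nahon for $n=2$ \cite{BLMN}, and by Hu, Liu, Wu and Zou for $n\ge3$ \cite{HLWZ}. All these examples occupy more than half of the sphere. It is therefore natural to expect the following.

\begin{conjecture}\label{conj}
Inequality \eqref{eq:AB} holds for every domain $\Omega\subset\Sn^n$ with $|\Omega|\le|\Sn^n|/2$.
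\end{conjecture}

Even the consequence $\mu_1(\Omega)\le\mu_1(B_\Omega)$ has been open. The question was raised by Langford and Laugesen \cite{LL}, is the first open problem in \cite{BLMN}, and is recorded as unresolved in \cite{HLWZ}. Bucur, Martinet and Nahon answered it for domains that avoid a ball of volume $|\Omega|$ \cite{BMN}. Simply connected domains in $\Sn^2$ can be treated by conformal methods \cite{Bandle,LL,PS,CYharm}. For general domains there is an obstruction. Numerical computations in \cite{BMN} indicate that the inequality is false for densities $0\le\rho\le1$ of mass less than half, so that mass transplantation alone cannot prove it.

Our first result settles the question in every dimension.

\begin{theorem}\label{thm:first}
Let $\Omega\subset\Sn^n$ be a domain with $|\Omega|\le|\Sn^n|/2$. Then
$$
        \mu_1(\Omega)\le\mu_1(B_\Omega),
$$
with equality if and only if $\Omega$ is a geodesic ball.
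\end{theorem}

Our second result proves Conjecture \ref{conj}, in a stronger form, up to a volume fraction that does not degenerate with the dimension.

\begin{theorem}\label{thm:sum}
Let $\Omega\subset\Sn^n$ be a domain, and suppose that the radius $R$ of $B_\Omega$ satisfies $\cos R\ge n^{-1/2}$. This holds whenever $|\Omega|\le|\Sn^n|/7$. Then
\begin{equation}\label{eq:shifted}
        \sum_{j=1}^n\frac1{\mu_j(\Omega)+\sin^{-2}R}\ge\frac n{\mu_1(B_\Omega)+\sin^{-2}R},
\end{equation}
and consequently \eqref{eq:AB} holds. In either inequality, equality holds if and only if $\Omega$ is a geodesic ball.
\end{theorem}

The stronger inequality \eqref{eq:shifted} also holds under the hypotheses of \cite{YZ}; see Remark \ref{rem:YZ}. We do not prove the full $n$-term inequality of Conjecture \ref{conj} when $0\le\cos R<n^{-1/2}$. In that range, the proof of Theorem \ref{thm:first} yields a fixed proportion of the terms.

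\begin{corollary}\label{cor:k}
If $\Omega\subset\Sn^n$ is a domain with $|\Omega|\le|\Sn^n|/2$ and $1\le k\le n/12$, then
$$
        \sum_{j=1}^k\frac1{\mu_j(\Omega)}\ge\frac k{\mu_1(B_\Omega)}.
$$
\end{corollary}

The same proof shows that $\mu_1(\Omega)<n$ whenever $|\Sn^n|/2<|\Omega|<|\Sn^n|$ (Proposition \ref{prop:large}).

\subsection{Proof strategy}
We use trial maps with $n+1$ components instead of $n$. For Theorem \ref{thm:first}, the eigenfunctions of a ball $B$ are extended outside $B$ by a translate of the position vector $x$. Mass transplantation for this map loses a term equal to $|\Omega\triangle B|$. To recover it, we subtract the corrector
$$
        w=\nabla\phi+\phi x,\qquad \Delta\phi=\chi:=\one_\Omega-\one_B .
$$
By Bochner's formula, the corrector gains $\int\chi^2$. The gain equals the loss because $\chi^2=|\chi|$, and this is where sets differ from densities. Using the gradient of such a potential as a trial field is a classical device behind the Hashin--Shtrikman bounds for composites \cite{HS}; see also \cite{Silvestre}. The lower-order terms are controlled by an ODE estimate and by the rearrangement inequality of Baernstein and Taylor \cite{BT}. A degree argument provides the $n+1$ orthogonality conditions.

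For Theorem \ref{thm:sum} no corrector is needed. We extend the eigenfunctions by sphere-valued maps with small energy density, and bound a combination of the stiffness and mass forms by a multiple of the identity. The idea of estimating these two forms jointly comes from \cite{HLT,YZ}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools common to both proofs. Theorem \ref{thm:first} is proved in Section \ref{sec:first}, and Theorem \ref{thm:sum} and Corollary \ref{cor:k} in Section \ref{sec:sum}. Appendix \ref{app} verifies the constant $1/7$.

\section{Common preliminaries}\label{sec:prelim}

We normalize the volume so that $|\Sn^n|=1$. Integrals with no indicated domain are over $\Sn^n$. The position vector in $\RR^{n+1}$ is $x$. For maps $V,V'$ with values in $\RR^{n+1}$, put
$$
        \langle\nabla V,\nabla V'\rangle=\sum_i\langle\nabla V_i,\nabla V_i'\rangle,
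        \qquad
        \dv V=\langle\nabla V,\nabla x\rangle .
$$
For tangent fields, $\dv$ is the usual divergence. Also $\dv x=|\nabla x|^2=n$. We use without further comment that two Lipschitz domains which agree almost everywhere are equal.

Fix $0<R\le\pi/2$. Given $p\in\Sn^n$, let $B=B_R(p)$ and write
$$
        x=zp+\sin t\,\xi,\qquad t=d(p,x),\qquad z=\cos t,\qquad \xi\perp p,\quad|\xi|=1 .
$$
We abbreviate
$$
        s=\sin R,\qquad c=\cos R,\qquad \theta=|B|,\qquad \lambda=\mu_1(B),\qquad a=\lambda-n .
$$

\subsection{The first eigenfunctions of a spherical ball}
It is known \cite{AB1995}, \cite[Lemma 4.1]{YZ} that the eigenspace of $\lambda$ is spanned by the components of $f(t)\xi$, where
\begin{equation}\label{eq:ode}
        f''+(n-1)\cot t\,f'+\Bigl(\lambda-\frac{n-1}{\sin^2t}\Bigr)f=0,
        \qquad f(0)=f'(R)=0,
\end{equation}
and $f'>0$ on $(0,R)$. We normalize $f(R)=s$ and put $U=f(t)\xi$ on $B$. Then
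\begin{equation}\label{eq:weak}
        \int_B\langle\nabla U,\nabla V\rangle=\lambda\int_BU\cdot V
        \qquad\text{for all }V\in H^1(B;\RR^{n+1}).
\end{equation}

\begin{lemma}\label{lem:radial}
We have
\begin{equation}\label{eq:a}
        a\int_0^Rf\sin^nt\,dt=cs^n,\qquad 0\le\lambda c^2\le a,
\end{equation}
and, for $0<t\le R$,
\begin{gather}
        \sin t\le f\le s,\qquad fz-f'\sin t\le c\sin t,\label{eq:f1}\\
        f'^2+f^2/s^2\ge1,\qquad f\le s\cos(R-t).\label{eq:f2}
\end{gather}
\end{lemma}

\begin{proof}
Equation \eqref{eq:ode} gives $\bigl(\sin^{n-1}t\,(fz-f'\sin t)\bigr)'=af\sin^nt$. Hence
$$
        fz-f'\sin t=a\,r(t)\sin t,\qquad r(t):=\frac1{\sin^nt}\int_0^tf(\tau)\sin^n\tau\,d\tau .
$$
At $t=R$ this reads $a\,r(R)=c$, which is the identity in \eqref{eq:a}. Thus $a\ge0$, so $f/\sin t$ is nonincreasing and $f\ge\sin t$. Since $f$ and $\sin$ increase while $\cos$ decreases,
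\begin{equation}\label{eq:r}
        nz\,r(t)\le\frac{f(t)\sin t}{\sin^nt}\int_0^tn\sin^{n-1}\tau\cos\tau\,d\tau=f\sin t .
\end{equation}
Therefore $r'=f-n\cot t\,r\ge0$ and $ar\le c$, which completes \eqref{eq:f1}. At $t=R$, \eqref{eq:r} gives $nc^2\le as^2$. This is equivalent to $\lambda c^2\le a$, and also to $\lambda s^2\ge n$.

By \eqref{eq:ode} and \eqref{eq:r},
$$
        f''+\lambda f=\frac{n-1}{\sin^2t}\bigl(f\sin^2t+azr\sin t\bigr)\le\frac{n-1}n\lambda f .
$$
So $f''\le-f/s^2\le-f$. It follows that $f'^2+f^2/s^2$ and $f'\cos(R-t)-f\sin(R-t)$ are nonincreasing. Their values at $R$ are $1$ and $0$. This gives the first part of \eqref{eq:f2}. It also shows that $f/\cos(R-t)$ is nondecreasing, which gives the second.
\end{proof}

\subsection{A trace inequality}

\begin{lemma}\label{lem:trace}
Let $\gamma\ge0$ and $k\ge1$. Let $W\in H^1(\Omega;\RR^{n+1})$ have mean zero, and put $m=\int_\Omega|W|^2$. Suppose that $m>0$, that $\int_\Omega|\nabla W|^2\le\lambda m$, and that
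$$
        \int_\Omega\Bigl(|\nabla(v\cdot W)|^2+\gamma(v\cdot W)^2\Bigr)\le\frac{(\lambda+\gamma)m}k
        \qquad\text{for all unit }v\in\RR^{n+1}.
$$
Then
$$
        \sum_{j=1}^k\frac1{\mu_j(\Omega)+\gamma}\ge\frac k{\lambda+\gamma},
$$
and the inequality is strict if $\int_\Omega|\nabla W|^2<\lambda m$.
\end{lemma}

\begin{proof}
Expand $W=\sum_{j\ge1}b_ju_j$ in $L^2$-orthonormal Neumann eigenfunctions, with $b_j\in\RR^{n+1}$. Taking $v$ parallel to $b_j$ gives $(\mu_j+\gamma)|b_j|^2\le(\lambda+\gamma)m/k$. Hence
$$
        (\mu_k-\lambda)m\le\sum_{j\ge1}(\mu_k-\mu_j)|b_j|^2
        \le\frac{(\lambda+\gamma)m}k\sum_{j=1}^k\Bigl(\frac{\mu_k+\gamma}{\mu_j+\gamma}-1\Bigr).
$$
Add $(\lambda+\gamma)m$ to both sides and divide by $(\mu_k+\gamma)m$. The first inequality above is strict when $\int_\Omega|\nabla W|^2<\lambda m$.
\end{proof}

\subsection{A centering lemma}

\begin{lemma}\label{lem:degree}
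Let $F:\Sn^n\times[0,1]\to\RR^{n+1}$ be continuous. If $F(p,0)\cdot p\le0$ for all $p$, and $F(p,1)$ does not depend on $p$, then $F$ has a zero.
\end{lemma}

\begin{proof}
Otherwise $F/|F|$ is a homotopy from $F(\cdot,0)/|F(\cdot,0)|$ to a constant map. But the segment from $F(p,0)$ to $-p$ avoids the origin, so the former map has degree $(-1)^{n+1}$.
\end{proof}

\section{The first eigenvalue}\label{sec:first}

In this section $|\Omega|=\theta\le1/2$. The center $p$ is arbitrary until Section \ref{ss:proof}. Put
$$
        \chi=\one_\Omega-\one_B,\qquad I=\int|\chi|\,|z-c|,\qquad
        Q(V,V')=\int_\Omega\bigl(\langle\nabla V,\nabla V'\rangle-\lambda V\cdot V'\bigr),
$$
and $Q(V)=Q(V,V)$. The function $\chi$ has mean zero and the sign of $c-z$. Hence, for a Lipschitz function $h=h(z)$,
\begin{equation}\label{eq:slope}
        h_z\le L\quad\Longrightarrow\quad-\int\chi h=-\int\chi\,\bigl(h-h(c)\bigr)\le LI .
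\end{equation}
In the same way, $-\int\chi z=I$.

\subsection{The trial map and its corrector}
Extend $U$ to a Lipschitz map $U=U_p$ on $\Sn^n$ by setting $U=x-cp$ outside $B$. Let
$$
        Y=x-cp-U .
$$
Then $Y=0$ outside $B$, while on $B$
$$
        |Y|^2=(f-\sin t)^2+(z-c)^2,\qquad \dv U=f'z+(n-1)\frac f{\sin t}\ge n-1 .
$$

\begin{lemma}\label{lem:slack}
On $B$ we have
\begin{align}
        \Sigma&:=2(\dv U-n+1)-2\lambda f(f-\sin t)\ge(a+2)|Y|^2,\label{eq:Sigma}\\
        S&:=2(\dv U-n+1)+\lambda(s^2-f^2)\ge2\lambda c(z-c)+(\lambda+a+2)|Y|^2 .\label{eq:S}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, $(\dv U)'=(n-2)f'\sin t-\lambda fz$. Using \eqref{eq:f1}, we get
\begin{align*}
        \tfrac12\Sigma'&=f'\bigl((n-2+\lambda)\sin t-2\lambda f\bigr)\le-(a+2)f'\sin t,\\
        \tfrac12(|Y|^2)'&=(f-\sin t)f'-fz+c\sin t\ge-f'\sin t .
\end{align*}
Thus $\Sigma-(a+2)|Y|^2$ is nonincreasing in $t$. It vanishes at $t=R$, which proves \eqref{eq:Sigma}. Since $s^2-\sin^2t=2c(z-c)+(z-c)^2$, we have $S=\Sigma+2\lambda c(z-c)+\lambda|Y|^2$, and \eqref{eq:S} follows.
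\end{proof}

Let $\phi\in H^2(\Sn^n)$ solve $\Delta\phi=\chi$ with $\int\phi=0$, and define
$$
        w=\nabla\phi+\phi x\in H^1(\Sn^n;\RR^{n+1}).
$$
The derivative of $w$ along a tangent vector $e$ is $\nabla^2\phi(e)+\phi e$. Together with Bochner's formula $\int|\nabla^2\phi|^2=\int(\Delta\phi)^2-(n-1)\int|\nabla\phi|^2$, this gives
\begin{equation}\label{eq:w}
        \dv w=\Delta\phi+n\phi,\qquad
        \int|\nabla w|^2=\int(\Delta\phi)^2-(n+1)\int|\nabla\phi|^2+n\int\phi^2 .
\end{equation}
Since $\nabla^2z$ is $-z$ times the metric, integration by parts gives, for every $u\in H^2(\Sn^n)$,
\begin{equation}\label{eq:parts}
        \int\Delta u\,\langle\nabla z,\nabla u\rangle=-\frac{n-2}2\int z|\nabla u|^2,\qquad
        \int zu\,\Delta u=-\int z|\nabla u|^2-\frac n2\int zu^2 .
\end{equation}
As $p\cdot w=\langle\nabla z,\nabla\phi\rangle+z\phi$, it follows that
\begin{equation}\label{eq:pw}
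        \int\chi\,p\cdot w=-\frac n2\int z\bigl(|\nabla\phi|^2+\phi^2\bigr).
\end{equation}

\subsection{Estimates for the potential}
For an integrable kernel $K$, write $K*u(x)=\int K(x\cdot y)u(y)\,dy$. We use the following theorem of Baernstein and Taylor \cite{BT}. If $K\ge0$ is nondecreasing and $u,v\ge0$ are bounded, then
\begin{equation}\label{eq:BT}
        \int u\,(K*v)\le\int u^*\,(K*v^*),
\end{equation}
where $u^*$ is the nondecreasing function of $z$ equimeasurable with $u$. Unbounded kernels are covered by monotone convergence.

\begin{lemma}\label{lem:potential}
The function $\phi$ satisfies
$$
        \textup{(a)}\ \ n\int z|\nabla\phi|^2\le2I,\qquad
        \textup{(b)}\ \ a\int_\Omega\phi\le\lambda cI,\qquad
        \textup{(c)}\ \ n\int z\phi^2\le\frac2{\sqrt{n+4}}\int|\nabla\phi|^2 .
$$
\end{lemma}

\begin{proof}
Let $Gu$ be the mean-zero solution of $-\Delta Gu=u-\int u$. Then $Gu=g*u$, where
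$$
        g'(\sigma)=(1-\sigma^2)^{-n/2}\int_{-1}^\sigma(1-r^2)^{n/2-1}\,dr .
$$
The substitution $1+r=\tau(1+\sigma)$ gives
$$
        K(\sigma):=(1-\sigma)g'(\sigma)=\int_0^1\Bigl(\tau^2+\frac{2\tau(1-\tau)}{1-\sigma}\Bigr)^{n/2-1}d\tau .
$$
Thus $K$ is nondecreasing with $K(-1)=2/n$, and $g'$ is positive and increasing. For $z\ge0$ we also have
$$
        z\,g'(-z)\le(1-z^2)^{-n/2}\int_z^1r(1-r^2)^{n/2-1}\,dr=\frac1n .
$$

Let $\Phi=G\one_B$, so that $G\one_\Omega=\Phi-\phi$. The function $\Phi$ is $C^1$ and depends only on $z$. Its derivative is $\Phi_z=(1-\theta)g'(-z)$ for $z\ge c$, and $\Phi_z=\theta g'(z)$ for $z\le c$. Consequently
\begin{equation}\label{eq:Phi}
        0\le\Phi_z\le(1-\theta)g'(-c),\qquad z\Phi_z\le\frac{1-\theta}n .
\end{equation}

(a) Suppose first that $n\ge3$, and let $u$ be bounded. We compute $\int u\langle\nabla z,\nabla Gu\rangle$ in two ways. Its kernel is $g'(x\cdot y)\bigl(z(y)-(x\cdot y)z(x)\bigr)$, whose symmetrization is $\frac12(z(x)+z(y))K(x\cdot y)$. So it equals $\int zu\,(K*u)$. On the other hand, by $u=\int u-\Delta Gu$ and \eqref{eq:parts}, it equals $\int u\int zu+\frac{n-2}2\int z|\nabla Gu|^2$. With $K_0=K-2/n\ge0$, we obtain
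\begin{equation}\label{eq:K0}
        \int zu\,(K_0*u)=\frac{n-2}2\Bigl(\int z|\nabla Gu|^2+\frac2n\int u\int zu\Bigr).
\end{equation}
Now $z\one_\Omega\le c\one_\Omega+(z-c)_+$ and $c\ge0$. Applying \eqref{eq:BT} to each of the two terms gives
$$
        \int z\one_\Omega\,(K_0*\one_\Omega)\le\int\bigl(c\one_B+(z-c)_+\bigr)(K_0*\one_B)=\int z\one_B\,(K_0*\one_B).
$$
By \eqref{eq:K0} and $-\int\chi z=I$, this says that
$$
        \int z|\nabla\phi|^2\le2\int z\langle\nabla\Phi,\nabla\phi\rangle+\frac{2\theta}nI .
$$
Choose $h(z)$ with $h_z=z\Phi_z$. The integral on the right is $-\int\chi h$, which is at most $(1-\theta)I/n$ by \eqref{eq:slope} and \eqref{eq:Phi}. This proves (a) for $n\ge3$.

If $n=2$, then $g'(\sigma)=1/(1-\sigma)$ and $\theta=(1-c)/2$, so $\Phi_z\le1/2$. Inequality \eqref{eq:BT} for the kernel $g-g(-1)$ gives $\int|\nabla(\Phi-\phi)|^2\le\int|\nabla\Phi|^2$. Hence
$$
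        \int z|\nabla\phi|^2\le\int|\nabla\phi|^2\le-2\int\chi\Phi\le I .
$$

(b) Since $\int\chi\phi=-\int|\nabla\phi|^2\le0$, we have
$$
        \int_\Omega\phi\le\int_B\phi=-\int\chi\Phi\le g'(-c)\,I,
        \qquad g'(-c)=s^{-n}\int_0^R\sin^{n-1}t\,dt .
$$
Taking $V=x$ in \eqref{eq:weak} and using $\dv U\ge n-1$ gives
$$
        \lambda\int_0^Rf\sin^nt\,dt\ge(n-1)\int_0^R\sin^{n-1}t\,dt .
$$
By \eqref{eq:a}, $a\,g'(-c)\le\lambda c/(n-1)\le\lambda c$.

(c) By homogeneity assume $\int\phi^2=1$. Put $E=\int|\nabla\phi|^2\ge n$ and $\zeta=\int z\phi^2$. Since $\int z^2\phi^2\ge\zeta^2$,
$$
        n|\zeta|=2\Bigl|\int\phi\,\langle\nabla z,\nabla\phi\rangle\Bigr|\le2\sqrt{(1-\zeta^2)E}.
$$
Thus $\zeta^2\le4E/(n^2+4E)$, and
$$
        \Bigl(\frac{n\zeta}E\Bigr)^2\le\frac{4n^2}{E(n^2+4E)}\le\frac4{n+4}. \qedhere
$$
\end{proof}

\subsection{Energy estimates}

\begin{proposition}\label{prop:energy}
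There is $\varepsilon=\varepsilon(n,R)>0$ such that, for every center $p$,
$$
        D:=Q(U-w)+\lambda\int_\Omega|w|^2\le-\varepsilon\int|\nabla\phi|^2 .
$$
\end{proposition}

\begin{proof}
We have $\nabla(U-w)=\nabla x-\nabla(Y+w)$. Expand the square, and enlarge the domain of the last term from $\Omega$ to $\Sn^n$:
$$
        \int_\Omega|\nabla(U-w)|^2\le\int_\Omega\bigl(n-2\dv Y-2\dv w\bigr)+\int|\nabla(Y+w)|^2 .
$$
By \eqref{eq:weak},
$$
        \int\langle\nabla Y,\nabla w\rangle=\int_B(\dv w-\lambda U\cdot w),\qquad
        \int_B\bigl(n-2\dv Y+|\nabla Y|^2\bigr)=\lambda\int_B|U|^2 .
$$
Therefore
\begin{equation}\label{eq:D}
        D\le\int\chi\bigl(n-2\dv Y-\lambda|U|^2\bigr)-2\int\chi\bigl(\dv w-\lambda U\cdot w\bigr)+\int|\nabla w|^2 .
\end{equation}

Since $\int\chi=0$, we may add the constant $\lambda s^2-n+1$ to the first bracket. It then equals $1-2\lambda c(c-z)$ outside $B$, and $S-1$ on $B$. By \eqref{eq:S} and $|\chi|=\chi^2$, the first term of \eqref{eq:D} is at most
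$$
        \int\chi^2-2\lambda cI-(\lambda+a+2)\int|\chi||Y|^2 .
$$
Next, $\dv w-\lambda U\cdot w=\chi-a\phi+\lambda c\,p\cdot w+\lambda Y\cdot w$. By \eqref{eq:pw}, the second term of \eqref{eq:D} equals
$$
        -2\int\chi^2-2a\int|\nabla\phi|^2+\lambda cn\int z\bigl(|\nabla\phi|^2+\phi^2\bigr)-2\lambda\int\chi\,Y\cdot w .
$$
The third term is given by \eqref{eq:w}. In the sum, the terms $\int\chi^2$ cancel. Lemma \ref{lem:potential}(a) and Young's inequality for the term $Y\cdot w$ now give
$$
        D\le-(n+1+2a)\int|\nabla\phi|^2+n\int\phi^2+\lambda cn\int z\phi^2+\frac{\lambda^2}{\lambda+a+2}\int|w|^2 .
$$
We have $|w|^2=|\nabla\phi|^2+\phi^2$ and $n\int\phi^2\le\int|\nabla\phi|^2$. By Lemma \ref{lem:potential}(c), the assertion holds with
$$
        \varepsilon=n+2a-\frac{n+1}n\cdot\frac{(n+a)^2}{n+2+2a}-\frac{2\lambda c}{\sqrt{n+4}} .
$$

It remains to check that $\varepsilon>0$. The Cauchy--Schwarz inequality gives $\frac{(n+a)^2}{n+2+2a}\le\frac{n^2}{n+2}+\frac a2$, and \eqref{eq:a} gives $(\lambda c)^2\le a(n+a)$. Hence
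$$
        \varepsilon\ge\frac n{n+2}+a-2\sqrt{\frac{a(n+a)}{n+4}} .
$$
The right side is positive, because
$$
        \Bigl(\frac n{n+2}+a\Bigr)^2-\frac{4a(n+a)}{n+4}
        =\frac n{n+4}\Bigl(a-\frac n{n+2}\Bigr)^2+\frac{4n^2}{(n+2)^2(n+4)} . \qedhere
$$
\end{proof}

\begin{lemma}\label{lem:cross}
For every center $p$, we have $Q(U-w,x)\le0$.
\end{lemma}

\begin{proof}
By \eqref{eq:weak} and $\int\chi=0$,
$$
        Q(U,x)=\int\chi h,\qquad h=\dv U-\lambda U\cdot x+\lambda s^2-n+1 .
$$
Outside $B$ we have $h=1-\lambda c(c-z)$. On $B$, \eqref{eq:S} gives
$$
        h=\frac S2+\frac\lambda2\bigl((f-\sin t)^2+s^2-\sin^2t\bigr)\ge\lambda c(z-c).
$$
Thus $Q(U,x)\le|\Omega\setminus B|-\lambda cI$. By \eqref{eq:w},
$$
        Q(w,x)=\int_\Omega(\chi-a\phi)=|\Omega\setminus B|-a\int_\Omega\phi .
$$
Subtract and apply Lemma \ref{lem:potential}(b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}\label{ss:proof}
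We have $U_p\cdot p=\min\{z-c,0\}\le0$. So Lemma \ref{lem:degree} provides $p\in\Sn^n$ and $\alpha\in[0,1]$ such that, with $\beta=1-\alpha$,
$$
        \int_\Omega(\beta U_p+\alpha x)=0 .
$$
Fix this center, and let $\bar w$ be the mean of $w$ over $\Omega$. The map
\begin{equation}\label{eq:W}
        W=\beta(U-w+\bar w)+\alpha x
\end{equation}
has mean zero on $\Omega$. Since $|\Omega||\bar w|^2\le\int_\Omega|w|^2$ and $Q(x)=-a|\Omega|$, Proposition \ref{prop:energy} and Lemma \ref{lem:cross} give
\begin{equation}\label{eq:QW}
\begin{aligned}
        Q(W)&=Q\bigl(\beta(U-w)+\alpha x\bigr)+\lambda\beta^2|\Omega||\bar w|^2\\
        &\le\beta^2D+2\alpha\beta\,Q(U-w,x)+\alpha^2Q(x)
        \le-\beta^2\varepsilon\int|\nabla\phi|^2-\alpha^2a|\Omega| .
\end{aligned}
\end{equation}

Suppose that $\mu_1(\Omega)\ge\lambda$. Then $Q$ is nonnegative on maps of mean zero. If $\beta>0$, then \eqref{eq:QW} forces $\phi=0$, so $\chi=0$ and $\Omega=B$.

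If $\beta=0$, then $x$ has mean zero on $\Omega$ and $Q(x)=0$. It follows that $Q(x,X)=0$ for all maps $X$ of mean zero, and also for constant $X$. Hence $\int_\Omega\dv X=0$ for every smooth tangent field $X$ on $\Sn^n$. This makes $\one_\Omega$ constant, which is impossible.

Thus either $\mu_1(\Omega)<\lambda$, or $\Omega$ is a geodesic ball. \qed

\begin{proposition}\label{prop:large}
If $\Omega\subset\Sn^n$ is a domain with $1/2<|\Omega|<1$, then $\mu_1(\Omega)<n$.
\end{proposition}

\begin{proof}
Take $R=\pi/2$, so that $\lambda=n$ and $a=c=0$. Now $\int\chi=\delta:=|\Omega|-1/2$, and we define $\phi$ by $\Delta\phi=\chi-\delta$, $\int\phi=0$. Inequality \eqref{eq:D} is unchanged, and parts (a) and (b) of Lemma \ref{lem:potential} are not needed.

In the proof of Proposition \ref{prop:energy}, adding the constant $\lambda s^2-n+1=1$ now produces the extra term $-\delta$. Moreover, $-2\int\chi\Delta\phi+\int(\Delta\phi)^2=-\int\chi^2+\delta^2$. Hence $D\le-\delta+\delta^2<0$. In the proof of Lemma \ref{lem:cross} we obtain $Q(U,x)\le|\Omega\setminus B|-\delta$ and $Q(w,x)=|\Omega\setminus B|-\delta|\Omega|$. So again $Q(U-w,x)\le0$.

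Choose $p$ and $\beta$ as above. If $\beta>0$, then $Q(W)<0$. If $\beta=0$, the assumption $\mu_1(\Omega)\ge n$ leads to the same contradiction as before.
\end{proof}

\section{Reciprocal sums}\label{sec:sum}

\subsection{Admissible maps}
Assume that $c\ge n^{-1/2}$, or equivalently $ns^2\le n-1$. For a Lipschitz map $V$ and $v\in\RR^{n+1}$, put
$$
        \cE_V(v)=|\nabla(v\cdot V)|^2+s^{-2}(v\cdot V)^2 .
$$
Let $v'=v-(v\cdot p)p$. On $B$, \eqref{eq:f1} and \eqref{eq:f2} give $|\nabla U|^2\ge n-1$ and
\begin{equation}\label{eq:EU}
        \cE_U(v)=\Bigl(f'^2+\frac{f^2}{s^2}\Bigr)(v\cdot\xi)^2+\frac{f^2}{\sin^2t}\bigl(|v'|^2-(v\cdot\xi)^2\bigr)\ge|v'|^2 .
\end{equation}
Call a Lipschitz map $V:\Sn^n\to\RR^{n+1}$ \emph{admissible} for $p$ if, almost everywhere and for all $v$,
\begin{alignat}{4}
        |V|&\ge f,&\qquad|\nabla V|^2&\le|\nabla U|^2,&\qquad\cE_V(v)&\le\cE_U(v)+(v\cdot p)^2&\qquad&\text{on }B,\label{eq:in}\\
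        |V|&=s,&|\nabla V|^2&\le n-1,&\cE_V(v)&\le|v|^2&&\text{outside }B.\label{eq:out}
\end{alignat}

\begin{lemma}\label{lem:admissible}
There are a center $p$ and a map $W$, admissible for $p$, with $\int_\Omega W=0$.
\end{lemma}

\begin{proof}
The map $sx$ satisfies $|\nabla(sx)|^2=ns^2\le n-1$ and $\cE_{sx}(v)\le|v|^2$. By \eqref{eq:EU}, it is admissible for every $p$. For $R\le\tau\le\pi/2$, define
$$
        V_\tau=
        \begin{cases}
        \sin\tau\,U+s\cos\tau\,p,&t\le R,\\
        s(\sin\tau\,\xi+\cos\tau\,p),&R\le t\le\tau,\\
        sx,&t\ge\tau .
        \end{cases}
$$
On $B$ we have $|V_\tau|^2=f^2\sin^2\tau+s^2\cos^2\tau\ge f^2$ and $\nabla V_\tau=\sin\tau\,\nabla U$. The Cauchy--Schwarz inequality gives $s^{-2}(v\cdot V_\tau)^2\le s^{-2}(v\cdot U)^2+(v\cdot p)^2$. So \eqref{eq:in} holds. For $R<t<\tau$, the differential of $V_\tau$ has rank $n-1$, its nonzero singular values equal $s\sin\tau/\sin t\le1$, and its image is orthogonal to $V_\tau$. So \eqref{eq:out} holds, and $V_\tau$ is admissible.

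Next consider $(1-\sigma)V_R+\sigma sx$ for $0\le\sigma\le1$. This map equals $sx$ outside $B$. On $B$, the last two conditions in \eqref{eq:in} hold by convexity. For the first, use the unit vector $e=s\xi+cp$. By \eqref{eq:f1} and \eqref{eq:f2},
$$
        V_R\cdot e=s^2f+sc^2\ge f,\qquad sx\cdot e=s\cos(R-t)\ge f .
$$
Hence these maps are admissible as well.

We have constructed a path of admissible maps from $V_{\pi/2}$ to $sx$, depending continuously on $p$. Since $V_{\pi/2}\cdot p\le0$, Lemma \ref{lem:degree} applies to their integrals over $\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sum}}
Take $p$ and $W$ from Lemma \ref{lem:admissible}, and put $A=\int_Bf^2$. Since $|\Omega\setminus B|=|B\setminus\Omega|$, conditions \eqref{eq:in} and \eqref{eq:out} give
\begin{equation}\label{eq:mass}
        m:=\int_\Omega|W|^2\ge A+\int_{B\setminus\Omega}(s^2-f^2),\qquad
        \int_\Omega|\nabla W|^2\le\int_B|\nabla U|^2=\lambda A .
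\end{equation}
By rotational symmetry and \eqref{eq:weak}, $\int_B\cE_U(v)=N|v'|^2$ with $N=(\lambda+s^{-2})A/n$. By \eqref{eq:EU}, we have $N\ge|B|$, and $\cE_U(v)+(v\cdot p)^2\ge|v|^2$ on $B$. The same transplantation therefore gives, for $|v|=1$,
$$
        \int_\Omega\cE_W(v)\le\int_B\bigl(\cE_U(v)+(v\cdot p)^2\bigr)\le N\le\frac{(\lambda+s^{-2})m}n .
$$
Lemma \ref{lem:trace} with $\gamma=s^{-2}$ and $k=n$ yields \eqref{eq:shifted}. If $\Omega\ne B$, then $m>A$ by \eqref{eq:mass}, and the inequality is strict.

The function $y\mapsto y/(1-\gamma y)$ is convex and strictly increasing on $(0,1/\gamma)$, and it sends $1/(\mu+\gamma)$ to $1/\mu$. By Jensen's inequality, \eqref{eq:shifted} implies \eqref{eq:AB}, and strictness is preserved. Balls give equality because $\mu_1(B)=\dots=\mu_n(B)$. The assertion about $1/7$ is Lemma \ref{lem:seventh}. \qed

\begin{remark}\label{rem:YZ}
Inequality \eqref{eq:shifted} also holds for smooth domains in an open hemisphere, with no further restriction on $R$. It holds for bounded smooth domains in hyperbolic space too, with $s=\sinh R$ in place of $\sin R$. Indeed, \cite{YZ} constructs $n$ trial functions of mean zero whose mass and stiffness matrices satisfy
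$$
        \mathsf M\succeq a_0\mathrm{Id}+Z,\qquad 0\prec\mathsf K\preceq\lambda a_0\mathrm{Id}-s^{-2}Z,
$$
where $a_0>0$ and $Z$ is symmetric and trace-free. Let $z_1\ge\dots\ge z_n$ be the eigenvalues of $Z$. The min-max principle on the span of the first $j$ eigenvectors gives $(\mu_j+s^{-2})(a_0+z_j)\le(\lambda+s^{-2})a_0$. Divide by $\mu_j+s^{-2}$ and sum over $j$.
\end{remark}

\subsection{Proof of Corollary \ref{cor:k}}
We return to the notation of Section \ref{sec:first} and to the map $W$ of \eqref{eq:W}. It satisfies $Q(W)\le0$ and $\nabla W=\nabla x-\beta\nabla(Y+w)$. By \eqref{eq:weak}, \eqref{eq:Sigma} and \eqref{eq:w},
$$
        \int|\nabla Y|^2=\int_B(\dv Y-\lambda U\cdot Y)=\int_B\Bigl(1-\frac\Sigma2\Bigr)\le\theta,
        \qquad\int|\nabla w|^2\le\int\chi^2\le2\theta .
$$
So if $u\ge0$ is defined by $u^2\theta=\beta^2\int_\Omega|\nabla(Y+w)|^2$, then $u\le1+\sqrt2$. For unit $v$, the triangle inequality gives $\int_\Omega|\nabla(v\cdot W)|^2\le(1+u)^2\theta$.

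Next, $\dv Y\le\one_B$ and $n\|\phi\|_2\le\|\chi\|_2$. Hence
$$
        \int_\Omega\dv(Y+w)\le\theta+n\int_\Omega\phi\le(1+\sqrt2)\theta .
$$
It follows that
$$
        \lambda\int_\Omega|W|^2\ge\int_\Omega|\nabla W|^2\ge(n-5+u^2)\theta\ge\frac n{12}(1+u)^2\theta .
$$
The last inequality holds for $n=12$ because $u\le3$, and then for all $n\ge12$ because $(1+u)^2<12$. Now apply Lemma \ref{lem:trace} with $\gamma=0$. \qed

\appendix

\section{The volume threshold}\label{app}

\begin{lemma}\label{lem:seventh}
For every $n\ge2$, the ball $\{z>n^{-1/2}\}$ has normalized volume at least $1/7$.
\end{lemma}

\begin{proof}
The volume equals
$$
        \frac12-d_n\int_0^1\Bigl(1-\frac{y^2}n\Bigr)^{n/2-1}dy,\qquad
        d_n=\frac{\Gamma(\frac{n+1}2)}{\sqrt{\pi n}\,\Gamma(\frac n2)} .
$$
Put $b=\frac12-\frac1n\in[0,\frac12]$. The integrand is at most $e^{-by^2}$, so the integral is at most $1-b/3+b^2/10$. Watson's inequality $\Gamma(y+1)\ge\sqrt{y+1/4}\;\Gamma(y+1/2)$ for $y\ge0$ \cite{Watson}, taken at $y=n/2$, gives $d_n^{-2}\ge2\pi(5/4-b/2)$. It therefore suffices to show that
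$$
        1-\frac b3+\frac{b^2}{10}\le\frac5{14}\sqrt{2\pi\Bigl(\frac54-\frac b2\Bigr)}\qquad\text{for }0\le b\le\frac12 .
$$
The left side is convex and the right side is concave, so only the endpoints need checking. At $b=0$ the inequality reads $392\le125\pi$. At $b=1/2$ the left side is less than $0.86$ and the right side exceeds $0.89$.
\end{proof}

\end{document}
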